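# Nonlinear stability of slowly rotating Myers–Perry–de Sitter black holes in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that slowly rotating vacuum black holes with positive cosmological constant are nonlinearly asymptotically stable in every spacetime dimension, without symmetry assumptions. We also prove mode stability of Schwarzschild–de Sitter in every dimension, which was known analytically only up to dimension six. The nonlinear argument adapts Fang's four-dimensional bootstrap.

## 1. Results

Fix $n\ge2$ and $\lambda>0$, and consider in dimension $n+2$ the equation
$$\operatorname{Ric}(g)=(n+1)\lambda g.\tag{1}$$
The Schwarzschild–de Sitter solution is
$$g_*=-f\,d\bar t^{\,2}+f^{-1}dr^2+r^2\gamma,\qquad f=1-x-y,\quad x=2M_*r^{1-n},\quad y=\lambda r^2,$$
where $\gamma$ is the round metric on $S^n$. Let $M_*>0$ be any subextremal mass, so that $f$ has two simple positive zeros $r_-<r_+$. Fix a small $\delta>0$ and set
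$$\Sigma_i=[r_--i\delta,\ r_++i\delta]\times S^n,\qquad i=1,2,3.$$

Section 2 writes the Myers–Perry–de Sitter metrics as a smooth family $g_b$ of stationary solutions on $\mathbb R_t\times\Sigma_3$. The parameter $b=(M,A)\in\mathbb R\times\mathfrak{so}(n+1)$ is near $b_*=(M_*,0)$, and $g_{b_*}=g_*$. We write $g'(\dot b)$ for the derivative of this family at $b_*$, and $(\mathsf g_b,\mathsf k_b)$ for the initial data of $g_b$ on $\{0\}\times\Sigma_2$.

**Theorem 1 (nonlinear stability).** For every integer $J\ge2$ there are $N\in\mathbb N$, constants $\nu,\varepsilon_0,C>0$, and a neighbourhood $\mathcal B$ of $b_*$ with the following property. Let $b_0\in\mathcal B$, and let $(\mathsf g,\mathsf k)$ be smooth data on $\Sigma_2$ satisfying the constraint equations, with
$$\varepsilon:=\|(\mathsf g,\mathsf k)-(\mathsf g_{b_0},\mathsf k_{b_0})\|_{H^N\times H^{N-1}}\le\varepsilon_0 .$$
Then there are parameters $b_\infty$ and a smooth solution $g$ of (1) on $[0,\infty)\times\Sigma_1$, inducing $(\mathsf g,\mathsf k)$ on $\{0\}\times\Sigma_1$, such that
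$$|b_\infty-b_0|+\sup_{[0,\infty)\times\Sigma_1}e^{\nu t}\sum_{|I|\le J}|\partial^I(g-g_{b_\infty})|\le C\varepsilon .$$

Call a tensor *nondecaying* if it is a finite sum of terms $t^je^{\sigma t}h_{j\sigma}$, with $\operatorname{Re}\sigma\ge0$ and $h_{j\sigma}$ smooth and stationary.

**Theorem 2 (mode stability).** Let $h$ be a nondecaying solution on $\mathbb R\times\Sigma_2$ of the linearization of (1) at $g_*$, containing finitely many spherical harmonics. Then $h=g'(\dot b)+\mathcal L_Vg_*$ for some $\dot b$ and some smooth vector field $V$.

### Previous results

In four dimensions, Theorem 1 is due to Hintz and Vasy [HV], who name higher-dimensional black holes as a natural further problem. Fang [F] gave a second proof, with data small in $H^6$. Hintz, Petersen and Vasy [HPV] treat the full subextremal Kerr–de Sitter range, assuming mode stability. For Kerr, see [KS, H2, S]. All these results are four-dimensional.

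In higher dimensions, the nonlinear stability theorems known to me assume symmetry. They concern Bianchi IX perturbations of five-dimensional Schwarzschild [DH, Ho].

Kodama and Ishibashi [KI] reduced the linearized equations to master equations. They excluded growing modes in all dimensions for $\lambda=0$, but only in dimensions 4, 5 and 6 for $\lambda>0$ (see [IK]). Konoplya and Zhidenko [KZ] gave numerical evidence up to dimension 11.

To my knowledge, **Theorem 1 is new in every dimension $\ge5$, and Theorem 2 is new in every dimension $\ge7$.** We do not optimize $N$.

### Method

The key idea comes from [F]. One combines exponential decay in a low norm, obtained with derivative loss, with a lossless bound that allows a high norm to grow. Interpolation then closes the estimates. The background is selected on the last slice, and solving the true Einstein equations removes the need for constraint damping.

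We implement this on time slabs of fixed length, as Mavrogiannis [M] did for scalar waves, and we change gauge after each slab. As in [HV], mode stability is needed only at $b_*$. The new ingredient for Theorem 2 is a maximum principle (Lemma 4).

Besides standard local theory and the explicit metrics, we use two outside inputs: the linearized equations of [KI], and the resolvent estimates stated as Theorem A.

## 2. The stationary family

For $\omega\in S^n\subset\mathbb R^{n+1}$ put $\Xi=1-\lambda A^2$ and
$$W=\langle\omega,\Xi^{-1}\omega\rangle,\qquad U=\det(r-A)\,\langle\omega,(r^2-A^2)^{-1}\omega\rangle,$$
$$\mathcal V=(1-y)r^{-2}\det(r-A),\qquad \vartheta=W\,d\bar t-\langle\Xi^{-1}A\omega,d\omega\rangle,$$
$$G=-W(1-y)\,d\bar t^{\,2}+\langle d\omega,(r^2-A^2)\Xi^{-1}d\omega\rangle+\frac{\lambda\langle\omega,(r^2-A^2)\Xi^{-1}d\omega\rangle^2}{W(1-y)} .$$
The solutions of [GLPP], verified in all dimensions in [HHOY], are
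$$g_b=G+\frac{U\,dr^2}{\mathcal V-2M}+\frac{2M}{U}\vartheta^2 .$$
Putting $A$ in block diagonal form recovers their formulas, in a nonrotating frame.

The function
$$p:=\tfrac12rf'=\tfrac12(n-1)x-y$$
has negative derivative and one zero, which lies in $(r_-,r_+)$. Choose a smooth $\chi(r)\in[-1,1]$ with $\chi f'\ge0$, equal to $1$ near and below $r_-$ and to $-1$ near and above $r_+$. Set $t=\bar t+\Psi(r)$ and use $e^{B(r)}\omega$ as the new angular variable, where
$$\Psi'=\frac{2M\chi}{(1-y)(\mathcal V-2M)},\qquad B'=\frac{2M\chi\,A(r^2-A^2)^{-1}}{\mathcal V-2M}.$$
Where $\chi=\pm1$, the metric takes the Kerr–Schild form
$$G+\frac U{\mathcal V}dr^2+\frac{2M}U\Big(\vartheta\pm\frac U{\mathcal V}dr\Big)^2,$$
with $G$ and $\vartheta$ written in the new variables. Since $y<1$ on $\Sigma_3$, the metric $g_b$ extends to $\mathbb R\times\Sigma_3$, smoothly in $b$.

At $b_*$ we have
$$g_*^{tt}=\frac1f\Big(\frac{\chi^2x^2}{(1-y)^2}-1\Big)<0,\qquad g_*^{tr}=\frac{\chi x}{1-y},\qquad g_*^{rr}=f.\tag{2}$$
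Thus $t$ is a time function. Each $\mathbb R\times\partial\Sigma_i$ is spacelike, and future causal curves cross it outwards. The same holds for nearby metrics, so wave equations need no boundary conditions.

## 3. Proof of Theorem 2

Notation introduced in this section is local to it. Indices $a,b$ refer to the $(t,r)$ strip, and $D=r\partial_r$ at fixed $\bar t$. Each scalar, vector and tensor harmonic component of $h$ solves the linearized equation, so we treat them separately.

We use the following standard fact. A smooth solution of a regular singular ODE system that vanishes to infinite order at the singular point vanishes on both sides of it.

### 3.1 A criterion

Let $\mathcal Q=\{v\in L^2(r_-,r_+):\int f|v'|^2dr<\infty\}$.

**Lemma 3.** Let $w(r)>0$ and $P(r)$ be smooth and real. Suppose that
$$Q(v)=\int_{r_-}^{r_+}\big(wf|v'|^2+P|v|^2\big)\,dr>0\qquad\text{for all }0\ne v\in\mathcal Q.$$
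Then every nondecaying solution of $\nabla^a(w\nabla_au)=Pu$ on the strip is zero.

*Proof.* Applying a polynomial in $\partial_t$, we may assume $u=e^{\sigma t}v(r)$. On $(r_-,r_+)$ write $u=e^{\sigma\bar t}\phi$. Then
$$(wf\phi')'=(P+\sigma^2w/f)\phi,$$
and near $r_\pm$ the function $\phi$ is a smooth multiple of $|r-r_\pm|^{\sigma/|f'(r_\pm)|}$.

If $\operatorname{Re}\sigma>0$, integration by parts gives $Q(\phi)+\sigma^2\int w|\phi|^2/f=0$. Since $\sigma^2\notin(-\infty,0]$, we get $\phi=0$. If $\sigma=0$, it gives $Q(\phi)=0$, so again $\phi=0$.

If $\sigma\ne0$ is imaginary, then $\operatorname{Im}(wf\phi'\bar\phi)$ is constant. Its limits at $r_\pm$ are $\mp w|v|^2\operatorname{Im}\sigma$, so both vanish.

In all cases $v(r_\pm)=0$. The indicial roots of the equation for $v$ are $0$ and $-2\sigma/|f'(r_\pm)|$, and neither is a positive integer. So $v$ vanishes to infinite order at $r_\pm$, hence everywhere. ∎

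### 3.2 The scalar equations for $l\ge2$

Let $\Delta_\gamma S=-k^2S$ with $k^2=l(l+n-1)$. Subtracting a smooth nondecaying Lie derivative [KI, (2.7)–(2.8)], we arrange
$$h=(F_{ab}\,dy^ady^b+2r^2F\gamma)\,S.$$
Set $T_{ab}=r^{n-2}(F_{ab}-2Fg_{ab})$. By [KI, (2.11)], $\operatorname{tr}T=-2nr^{n-2}F$, so $T$ determines $h$. Put
$$X=T^{\bar t}{}_{\bar t},\qquad Y=T^r{}_r,\qquad Z=T^r{}_{\bar t},$$
and
$$m=k^2-n\ge n+2,\qquad z=\tfrac12n(n+1)x,\qquad q=1-z/n=f-p,$$
$$H=m+z=k^2-nq,\qquad \beta=q^2-(m+1)f,\qquad e=(n-1)(1-f).$$

The following identities hold for every real $m$, with $k^2=m+n$:
$$\begin{gathered}Df=2p,\qquad Dz=-(n-1)z,\qquad Dp=-(n-3)p-e,\\ D\beta=2\beta+2qH,\qquad n\beta+k^2p=-qH-(n-1)mf,\\ \beta-p^2=f(q-p-m-1),\qquad fH+\beta=p^2+f\big(e+(n-2)p\big).\end{gathered}\tag{3}$$

The functions
$$\zeta=-Z=-T(\nabla r,\partial_t),\qquad\tau=\partial_t\operatorname{tr}T,\qquad u=n\zeta-r\tau$$
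are smooth across the horizons and nondecaying. We use [KI, (2.24)] in the time-domain form of [KI, §3], whose unknowns are $\partial_tX,\partial_tY,Z$. Where $f\neq0$, equation (2.24c), the sum of (2.24a) and (2.24b), and (2.24d) read
$$\begin{aligned}D\zeta&=r\,\partial_tX,\\ fD\tau&=(p-2f)\tau+nf\,\partial_tX+k^2\zeta/r,\\ 0&=r\,\partial_t^2u+fH\,\partial_tX+\beta\tau+k^2p\,\zeta/r.\end{aligned}\tag{4}$$
For static perturbations, equations [KI, (4.2)] read
$$fDY=p(X-Y),\qquad pDX+\Big(\frac{p^2}f+e\Big)X=\Big(\frac{p^2}f+m+1-f\Big)Y.\tag{5}$$

Given the first equation of (4), the other two are equivalent to
$$H\zeta=-fDu-qu\tag{6}$$
and
$$r^2\partial_t^2u+fHD\zeta-\big(qH+(n-1)mf\big)\zeta-\beta u=0.$$
Put $\rho=z/H^2$, so that $D\rho/\rho=(n-1)(z-m)/H$. Eliminating $\zeta$ gives
$$\frac{r^2}{f}\partial_t^2u-\frac1\rho D(\rho fDu)+\mathcal Wu=0,\tag{7}$$
where
$$\mathcal W=m+1-\frac{(n-1)z}n-\frac{(n-1)q(z-m)}H=\frac{k^2}H\Big(m-\frac{n-2}nz\Big).$$

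Equation (7) has the form in Lemma 3, with $w=r\rho$ and $P=\rho\mathcal W/r$. In that form it holds on the whole strip by continuity. Call its quadratic form $Q_m$. The difficulty is that $\mathcal W$ can be negative when $n\ge5$.

### 3.3 Positivity

**Lemma 4.** Let $m>n-2$ be real. If $X,Y\in C^\infty([r_-,r_+])$ solve (5), then $X=Y=0$.

*Proof.* We may assume $X,Y$ are real. Let $\Theta=X-Y$. The first equation gives $\Theta(r_\pm)=0$.

On $(r_-,r_+)$ we have $0<f<1$, so $e>0$ and $\mu:=m-(n-2)(1-f)>0$. Substituting $DX=D\Theta+p\Theta/f$ into the second equation gives
$$\mu Y=pD\Theta+\Big(\frac{2p^2}f+e\Big)\Theta.\tag{8}$$
Apply $D$, using
$$DY=p\Theta/f,\qquad D\mu=2(n-2)p,\qquad De=-2(n-1)p,\qquad Dp+e=-(n-3)p.$$
Every term then has a factor $p$. As $p$ has only one zero, we may cancel it:
$$D^2\Theta+\Big(\frac{2p}f-n+3\Big)D\Theta=2(n-2)Y+\Big(\frac{\mu-4Dp}f+\frac{4p^2}{f^2}+2(n-1)\Big)\Theta .$$
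Eliminating $Y$ by (8), we obtain $D^2\Theta+c_1D\Theta=c_0\Theta$ with smooth coefficients on $(r_-,r_+)$, where
$$c_0=\frac{\mu-4Dp}f+\frac{4p^2}{f^2}+2(n-1)+\frac{2(n-2)}\mu\Big(\frac{2p^2}f+e\Big).$$
Since $Dp<0$, we have $c_0>0$. Thus $\Theta$ has neither a positive maximum nor a negative minimum. Hence $\Theta=0$, and (8) gives $Y=0$. ∎

**Proposition 5.** For every real $m>n-2$, the form $Q_m$ is positive definite on $\mathcal Q$.

*Proof.* The space $\mathcal Q$ is the form domain of a Legendre operator, so it embeds compactly in $L^2$. The minimum of $Q_m$ on the $L^2$ unit sphere is therefore attained. It is continuous in $m$, and it is positive for large $m$, because then $\mathcal W>0$. It suffices to show that it is never zero.

Suppose it is zero. A minimizer $u\ne0$ solves (7) with $\partial_t=0$. At each endpoint the indicial roots are $0,0$, and the logarithmic solution is not in $\mathcal Q$. So $u$ is smooth on $[r_-,r_+]$.

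Define $\zeta$ by (6), and now define
$$\eta=\zeta/r,\qquad X=D\eta+\eta,\qquad\tau=n\eta-u/r,\qquad Y=\tau-X.$$
Reversing the derivation of (7) gives
$$fD\tau=(p-2f)\tau+nfX+k^2\eta,\qquad fHX+\beta\tau+k^2p\eta=0.\tag{9}$$

Apply $D-p/f$ to the second equation, and substitute for $D\tau$ and $D\eta$. The result is $fH\,DX+c_XX+c_\tau\tau+c_\eta\eta=0$, where by (3)
$$\begin{aligned}c_X&=pH-(n-1)zf+n\beta+k^2p=-H\big((n-2)f+2q\big),\\ c_\tau&=D\beta-2\beta=2qH,\\ c_\eta&=k^2\big((\beta-p^2)/f+Dp-p\big)=-k^2H.\end{aligned}$$
Therefore
$$fDX=(n-2)fX-2qY+k^2\eta.\tag{10}$$

Subtracting (10) from the first equation of (9) gives the first equation of (5). Using (10) to eliminate $\eta$ from the second equation of (9) gives the second equation of (5).

By Lemma 4, $X=Y=0$. Then (10) gives $\eta=0$, so $u=r(n\eta-\tau)=0$. This is a contradiction. ∎

Return to the perturbation of §3.2. Lemma 3 and Proposition 5 give $u=0$. By (6) and (4), $Z=0$ and $X,Y$ are independent of time, so (5) holds.

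By (2), near each horizon $\nabla r$ equals $\pm\partial_t$ plus $f$ times a smooth vector field. Since $Z=0$, the function $X=-T(\partial_t,\partial_t)/f$ is smooth across the horizons. So is $Y=\operatorname{tr}T-X$.

Lemma 4 gives $X=Y=0$ between the horizons. The system (5) is regular singular at $r_\pm$ and regular beyond them, so $T=0$ everywhere. Thus the original perturbation is pure gauge.

### 3.4 The remaining harmonics

**Tensor harmonics.** By [KI, (5.3)], the amplitude satisfies the equation of Lemma 3 with $w=r^n$ and $P=l(l+n-1)r^{n-2}>0$. Hence it vanishes.

**Vector harmonics, $l\ge2$.** By [KI, (5.10)–(5.12)], the perturbation is determined modulo smooth gauge by $F^a=r^{1-n}\epsilon^{ab}\nabla_b\Omega$, where
$$\nabla^a(r^{-n}\nabla_a\Omega)=(l-1)(l+n)r^{-n-2}\Omega .$$
This equation expresses $\Omega$ through $F^a$, so $\Omega$ is nondecaying. Lemma 3 gives $\Omega=0$.

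**Vector harmonics, $l=1$.** Here $h=2r^2\alpha\cdot\langle A\omega,d\omega\rangle$, with $\alpha$ a one-form on the strip. By [KI, (5.17)], $d\alpha=Lr^{-n-2}dt\wedge dr$ with $L$ constant.

The tensor $g'(0,A)$ has this form, with $\alpha=-2M_*r^{-n-1}dt+c(r)\,dr$ and hence $L\ne0$. Subtracting a multiple of it, we get $\alpha=d\xi$. Then $h=\mathcal L_{\xi A\omega}\,g_*$.

**Scalar harmonics, $l=0$.** Use ingoing Eddington–Finkelstein coordinates $(v,r)$ on $\{r<r_+\}$. A gauge change removes the spherical part of $h$ and $h_{rr}$. Then $h$ is tangent to the family
$$-e^{2\psi}(1-2\mathfrak m r^{1-n}-y)\,dv^2+2e^\psi dv\,dr+r^2\gamma .$$
As in Birkhoff's theorem, the linearized equations give $d\dot{\mathfrak m}=0$ and $\partial_r\dot\psi=0$. Reparametrizing $v$ removes $\dot\psi$. The same holds in outgoing coordinates on $\{r>r_-\}$.

The constant $\dot{\mathfrak m}$ is the variation of the scalar $\frac12r^{n-1}(1-y-|\nabla r|^2)$, so it agrees in the two charts. After subtracting $g'(\dot{\mathfrak m},0)$, the tensor $h$ is pure gauge in each chart. On the overlap, the two gauge fields differ by a spherically symmetric Killing field, that is, by a constant multiple of $\partial_t$. So they can be patched together.

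**Scalar harmonics, $l=1$.** Write $h=S\,\mathfrak h_{ab}dy^ady^b+2j_ady^adS+2r^2KS\gamma$. The field $V=S\xi^a\partial_a+\xi\operatorname{grad}_\gamma S$ contributes
$$\mathfrak h_{ab}=2\nabla_{(a}\xi_{b)},\qquad j_a=\xi_a+r^2\partial_a\xi,\qquad K=\xi^r/r-\xi.\tag{11}$$

Work first in one component of $\{f\ne0\}$. Solving an ODE in $r$, we arrange $j_a=K=0$. Let $h_0=\mathfrak h^{\bar t}{}_{\bar t}$, $h_1=\mathfrak h_{\bar tr}$ and $h_2=\mathfrak h^r{}_r$. The residual gauge fields satisfy $fD\xi=-\xi$ and contribute $h_2=-(n+1)x\xi/f$. We can therefore make $h_2$ vanish at one radius for all $\bar t$. The Gauss–Codazzi equations now give, in turn:

- The $\bar t\bar t$ equation is $\partial_r(r^{n-1}fh_2)+r^{n-2}h_2=0$, so $h_2=0$.
- The $\bar tr$ equation is then $h_1\Delta_\gamma S=0$, so $h_1=0$.
- The $rr$ and radial–angular equations are then $fDh_0=h_0$ and $fDh_0=qh_0$. Since $q<1$, we get $h_0=0$.

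Thus the original $h$ equals $\mathcal L_Vg_*$ on $\{f\ne0\}$. To extend $V$, note that $|\mathrm{Weyl}|^2$ is a nonzero multiple of $r^{-2n-2}$. Its variation under $h$ is smooth and equals $V(|\mathrm{Weyl}|^2)$. Hence $\xi^r$ extends smoothly across the horizons. By (11), so do $\xi$ and $\xi_a$.

This proves Theorem 2. ∎

## 4. Wave gauge and linear decay

We take components in the coordinates $(t,r\omega)\in\mathbb R^{n+2}$. Cauchy data $u=(h,\partial_th)$ are measured in $\mathcal H^s=H^s\times H^{s-1}$, with norm $\|u\|_s$. Unless stated otherwise, they live on $\Sigma_2$.

Define
$$\Upsilon(g;g_b)_\mu=g_{\mu\kappa}g^{\alpha\beta}\big(\Gamma(g)-\Gamma(g_b)\big)^\kappa_{\alpha\beta}.$$
For $g=g_b+h$, the reduced equation $\operatorname{Ric}(g)-(n+1)\lambda g-\nabla_{(\mu}\Upsilon_{\nu)}=0$ has the form
$$g^{\mu\nu}\partial_\mu\partial_\nu h=\mathcal N(b,r\omega,h,\partial h),\qquad\mathcal N(b,r\omega,0,0)=0,\tag{12}$$
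with $\mathcal N$ smooth.

Call $(b,u)$ *admissible* if $u$ is smooth, the induced geometric data satisfy the constraints, and $\Upsilon=0$ at $t=0$. By the standard local theory, the solution of (12) then satisfies $\Upsilon=0$ and (1) in the domain of dependence of $\Sigma_2$.

Adding $dt\otimes\xi+\xi\otimes dt$ to $\partial_th$ preserves the geometric data and adds $g^{tt}\xi$ to $\Upsilon$. So the gauge condition can always be imposed by taking
$$\xi=-\Upsilon/g^{tt}.\tag{13}$$

The linearization of (12) is $\nabla^\alpha\nabla_\alpha h_{\mu\nu}+2R_{\mu\alpha\nu\beta}h^{\alpha\beta}=0$. Let $U_b(t)$ be its solution semigroup and $\mathcal A_b$ the generator. For a solution $h$, the one-form $\Upsilon_b'h=\operatorname{div}h-\frac12d\operatorname{tr}h$ satisfies
$$\big(\nabla^\alpha\nabla_\alpha+(n+1)\lambda\big)\Upsilon_b'h=0.\tag{14}$$
Let $\mathcal C_b:\mathcal H^{s+1}\to\mathcal H^s$ send the data of $h$ to the data of $\Upsilon'_bh$. This differential operator is smooth in $b$ and intertwines the two semigroups.

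For small admissible data and large $s$,
$$\|\mathcal C_bu\|_s\le C\|u\|_{s+1}^2.\tag{15}$$
Indeed, the nonlinear solution has $0=\Upsilon=\Upsilon_b'h+O(h\,\partial h)$. At $t=0$, its second time derivative differs from that of the linear solution by quadratic terms.

We use the following known result.

**Theorem A.** Let $P_b$ be the tensor wave operator of $g_b$ on one-forms or symmetric two-tensors, plus a stationary zeroth order term smooth in $b$. Let $\widehat P_b(\sigma)=e^{-\sigma t}P_be^{\sigma t}$ act on $\Sigma_2$. There are $\alpha_0>0$ and $s_0$ such that, for each $s\ge s_0$ and $\sigma_1>0$, the following hold uniformly for $b$ near $b_*$ and $-\alpha_0\le\operatorname{Re}\sigma\le\sigma_1$.

(a) The map $\widehat P_b(\sigma):\{v\in H^s:\widehat P_b(0)v\in H^{s-1}\}\to H^{s-1}$ is Fredholm of index zero. Its inverse is meromorphic, with smooth generalized resonant states. For bounded $\sigma$,
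$$\|v\|_{H^s}\le C\big(\|\widehat P_b(\sigma)v\|_{H^{s-1}}+\|v\|_{L^2}\big).$$

(b) For $|\operatorname{Im}\sigma|\ge C$ it is invertible, and $\|\widehat P_b(\sigma)^{-1}\|_{H^{s-1}\to H^s}\le C|\sigma|^C$.

The Fredholm theory is Vasy's [V], and the estimate at the trapped set is Dyatlov's [Dy]. Hintz [H1, Theorem 2.1 and its proof] establishes the estimates for tensors on stationary perturbations of Schwarzschild–de Sitter in every dimension.

Uniformity in $b$ is the perturbation theory of [V, §2.7] and [HV, §5.1]. The latter is written in four dimensions. Its hypotheses are the radial point structure, normal hyperbolicity of all orders, and a strict subprincipal inequality at the trapped set. These hold in all dimensions by [H1].

Fix an integer $s\ge\max(s_0,J+n+6)$.

**Lemma 6.** There are $\alpha>0$, an integer $\ell\ge2$, and uniformly bounded finite rank projections $\Pi_b$ on $\mathcal H^s$, commuting with $U_b(t)$, such that for $b,b'$ near $b_*$:

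(i) $\|U_b(t)(1-\Pi_b)u\|_s\le Ce^{-\alpha t}\|u\|_{s+\ell}$.

(ii) $\|(\Pi_b-\Pi_{b'})u\|_s\le C|b-b'|\,\|u\|_{s+1}$.

(iii) Let $\mathcal K=\operatorname{ran}\Pi_{b_*}\cap\ker\mathcal C_{b_*}$. The linear solution with data $e\in\mathcal K$ is $h_e=g'(\dot b(e))+\mathcal L_{V(e)}g_*$, where $\dot b$ and $V$ are linear in $e$.

(iv) If $\mathcal P$ is the $\mathcal H^1$-orthogonal projection onto $\mathcal K$, then for smooth $u$
$$\|\Pi_bu\|_s\le C\big(|\mathcal P\Pi_bu|+\|\mathcal C_bu\|_s\big).$$

*Proof.* Apply Theorem A at orders $s$ and $s+1$, both to the linearized equation and to (14). Take $\sigma_1$ above the growth bounds of the semigroups. The resolvent $R_b(\sigma)=(\sigma-\mathcal A_b)^{-1}$ is then meromorphic in the strip and polynomially bounded at infinity. For bounded $\sigma$ in the strip,
$$\|u\|_{s+1}\le C\big(\|(\sigma-\mathcal A_b)u\|_{s+1}+\|u\|_s\big).\tag{16}$$

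Choose $\alpha\in(0,\alpha_0)$ so that, at $b_*$, neither equation has a pole with $-\alpha\le\operatorname{Re}\sigma<0$. Let $\Gamma$ bound a rectangle $\{-\alpha\le\operatorname{Re}\sigma\le\sigma_1,\ |\operatorname{Im}\sigma|\le C\}$, with $C$ as in (b).

Both resolvents are uniformly bounded on $\Gamma$ for $b$ near $b_*$. Otherwise, (a) and Rellich's theorem would give a nonzero kernel element at $b_*$ for some $\sigma\in\Gamma$. Define
$$\Pi_b=\frac1{2\pi i}\oint_\Gamma R_b(\sigma)\,d\sigma .$$
This projection preserves real data. The identity $R_b-R_{b'}=R_b(\mathcal A_b-\mathcal A_{b'})R_{b'}$ proves (ii).

For $\sigma_2>\sigma_1$ and large $\ell$,
$$U_b(t)u=\frac1{2\pi i}\int_{\operatorname{Re}\sigma=\sigma_1}\frac{e^{\sigma t}}{(\sigma_2-\sigma)^{\ell}}\,R_b(\sigma)(\sigma_2-\mathcal A_b)^\ell u\,d\sigma .$$
Shift the contour to $\operatorname{Re}\sigma=-\alpha$. The residues sum to $U_b(t)\Pi_bu$, which proves (i).

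For $e\in\mathcal K$, the solution $h_e$ is smooth and nondecaying. By (14), $\Upsilon'_{b_*}h_e=0$, so $h_e$ solves the linearization of (1). The space $\mathcal K$ is finite dimensional and rotation invariant, so only finitely many harmonics occur. Applying Theorem 2 to a basis proves (iii).

For (iv), put $E_b=\operatorname{ran}\Pi_b$ and $d=\dim E_{b_*}$. Let $E\subset E_b$ be a complex $\mathcal A_b$-invariant subspace of dimension at most $d+1$. The operator $\mathcal A_b\Pi_b$ is uniformly bounded on $\mathcal H^s$. Applying (16) successively to the factors of the characteristic polynomial of $\mathcal A_b|_E$ gives $\|v\|_{s+1}\le C\|v\|_s$ on $E$. Hence, by (ii),
$$\|v-\Pi_{b_*}v\|_s\le C|b-b_*|\,\|v\|_s\qquad(v\in E).\tag{17}$$
So $\Pi_{b_*}$ is injective on $E$, which excludes $\dim E=d+1$. Thus $\dim E_b\le d$, and (17) holds on all of $E_b$.

On $E_{b_*}$, the expression $|\mathcal Pv|+\|\mathcal C_{b_*}v\|_{s-1}$ is a norm. By (17), it follows that $\|v\|_s\le C(|\mathcal Pv|+\|\mathcal C_bv\|_{s-1})$ on $E_b$. Finally $\mathcal C_b\Pi_b=\Pi_b^{(1)}\mathcal C_b$, where $\Pi_b^{(1)}$ is the corresponding projection for (14). This proves (iv). ∎

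## 5. A lossless estimate

The growth rate in the next lemma does not depend on the number of derivatives. The proof is a form of the red-shift commutation of Dafermos and Rodnianski [DR].

**Lemma 7.** There is $\kappa>0$ such that for every $N$ there are $C_N,\eta_N>0$ with the following property. If a smooth $h$ solves (12) on $[0,T']\times\Sigma_3$, and $\eta:=|b-b_*|+\sup|(h,\partial h)|\le\eta_N$, then on $\Sigma_3$
$$\|u(t)\|_N\le C_Ne^{\kappa t}\|u(0)\|_N\qquad(0\le t\le T').$$

*Proof.* Let $X=-\nabla^{g_*}t$. This field is future timelike, and $f'X^r\le0$ by (2). Let $E[v]\simeq\|v\|_{L^2}^2+\|\partial v\|_{L^2}^2$ be the $X$-energy with respect to $g$, plus the squared $L^2$ norm. The lateral fluxes have the good sign, so
$$\frac d{dt}E[v]\le CE[v]-\int_{\Sigma_3}(g^{\mu\nu}\partial_\mu\partial_\nu v)\cdot Xv\,\sqrt{|g|}.\tag{18}$$

Let $Z$ range over $\partial_t$ and the rotation fields $\Omega$, acting on components. For $0\le j\le i\le N-1$ put
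$$E_{ij}=\sum_{|I|=i-j}E[\partial_r^jZ^Ih].$$

Equation (12) is a first order quasilinear system for $w=(h,\partial h)$. Use it to replace time derivatives by spatial ones. Moser's inequalities then give $\sum E_{ij}\simeq\|u\|_N^2$. They also bound in $L^2$ any product of two or more derivatives of $w$, of total order at most $N-1$, by $C_N\eta\|u\|_N$.

Modulo first order terms,
$$g_*^{\mu\nu}\partial_\mu\partial_\nu=g_*^{tt}\partial_t^2+2g_*^{tr}\partial_t\partial_r+f\partial_r^2+r^{-2}\textstyle\sum\Omega^2 .$$
The right side commutes with $Z$. Commuting it with $\partial_r^j$ produces $jf'\partial_r^{j+1}$. The other top order terms are multiples of $\partial_t^2\partial_r^{j-1}$, $\partial_t\partial_r^j$ and $\Omega^2\partial_r^{j-1}$, which are controlled by $E_{i,j-1}$.

Thus $v=\partial_r^jZ^Ih$ satisfies
$$g^{\mu\nu}\partial_\mu\partial_\nu v=-jf'\partial_rv+O(|v|+|\partial v|)+\mathcal R,$$
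where the $O$-constant is independent of $N$ and, in lexicographic order,
$$\|\mathcal R\|_{L^2}^2\le C_N\sum_{(i',j')<(i,j)}E_{i'j'}+C_N\eta^2\|u\|_N^2 .$$

In (18), the term $-jf'\partial_rv$ contributes $jf'X^r|\partial_rv|^2+jf'X^t\partial_rv\cdot\partial_tv$. The first part is nonpositive. For the second, $\|\partial_tv\|_{L^2}^2\le CE_{i,j-1}$ when $j\ge1$. Consequently
$$E_{ij}'\le C_1E_{ij}+C_N\sum_{(i',j')<(i,j)}E_{i'j'}+C_N\eta^2\|u\|_N^2,$$
with $C_1$ independent of $N$.

The system is triangular apart from the last term. A sum $\mathcal E$ of the $E_{ij}$ with rapidly decreasing positive weights therefore satisfies $\mathcal E'\le(C_1+1+C_N'\eta^2)\mathcal E$. Take $\eta_N$ small and $2\kappa=C_1+2$. ∎

## 6. One step of the evolution

Put $s_1=s+\ell$, $s_2=s_1+n+2$ and $\nu=\alpha/2$. Since $\kappa$ is independent of $N$, we can fix $N>s_2$ so large that
$$\theta:=\frac{s_2-s}{N-s}\quad\text{satisfies}\quad\theta(\nu+\kappa+1)\le\frac\nu2.\tag{19}$$

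Extend $V(e)$, linearly in $e\in\mathcal K$, from $[-1,1]\times\Sigma_2$ to a field compactly supported in $(-2,2)\times\Sigma_3^\circ$. Let $\varphi_e$ be the time-one flow of $-V(e)$.

Let $T\ge2$ and let $(b,u)$ be admissible. Write
$$\mu=\|u\|_{s_2},\qquad a=\|\Pi_bu\|_s,\qquad\eta=|b-b_*|+\mu,$$
and assume $\eta\le\eta_0$, where $\eta_0$ is small depending on $T$ and $N$.

Extend $u$ to $\Sigma_3$ by a fixed linear extension operator, bounded on all Sobolev spaces. Equation (12) has a smooth solution $g=g_b+h$ on $[0,T+2]\times\Sigma_3$, and the local theory gives
$$\|h\|_{C^{s_1+1}}\le C\mu,\qquad\|u(T)-U_b(T)u\|_{s_1}\le C\mu^2.\tag{20}$$
The second bound holds because $h$ solves the linearized equation with a source quadratic in $(h,\partial h,\partial^2h)$.

For small $c>0$, the region $r_--2\delta-ct\le r\le r_++2\delta+ct$ has spacelike lateral boundary and lies in the domain of dependence of $\Sigma_2$. So $g$ satisfies (1) and $\Upsilon=0$ on a fixed neighbourhood of $[T-1,T+1]\times\Sigma_2$.

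Let $g^T=g_b+h^T$ be the translate of $g$ that moves time $T$ to time $0$. Define
$$e=\mathcal P\Pi_bU_b(T)u,\qquad b^+=b+\dot b(e),\qquad\tilde g=\varphi_e^*g^T .$$
Let $\tilde u$ be the data of $\tilde g-g_{b^+}$ on $\{0\}\times\Sigma_2$. Let $u^+$ be the result of applying the correction (13) to $\tilde u$. Then $(b^+,u^+)$ is admissible.

**Lemma 8.** With $C$ depending on $T$ and $N$, and with $C_N^*$ independent of $T$,
$$|e|+|b^+-b|\le Ca,\tag{21}$$
$$\|u^+-U_b(T)u\|_{s_1}\le C(a+\mu^2),\tag{22}$$
$$\|\Pi_{b^+}u^+\|_s\le C(\eta a+\mu^2),\tag{23}$$
$$\|u^+\|_N\le C_N^*e^{\kappa T}\|u\|_N+C\|u\|_s.\tag{24}$$

*Proof.* Estimate (21) holds because $\Pi_b$ commutes with $U_b(T)$. In particular $|e|\le C\eta$.

Write $\tilde g-g_{b^+}=\varphi_e^*h^T+(\varphi_e^*g_b-g_{b^+})$. Taylor's formula and Lemma 6(iii) give, in each fixed $C^k$ norm on $[-1,1]\times\Sigma_2$,
$$\varphi_e^*g_b-g_{b^+}=-h_e+O(\eta|e|).\tag{25}$$
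By (20), $\varphi_e^*h^T-h^T=O(\mu|e|)$ in $C^{s_1}$. Hence $\tilde u=u(T)-e+O(\eta|e|)$ in $\mathcal H^{s_1}$.

By covariance, $\Upsilon(\tilde g;\varphi_e^*g_b)=0$. Therefore
$$\Upsilon(\tilde g;g_{b^+})_\mu=\tilde g_{\mu\kappa}\tilde g^{\alpha\beta}\big(\Gamma(\varphi_e^*g_b)-\Gamma(g_{b^+})\big)^\kappa_{\alpha\beta}.\tag{26}$$
By (25), this equals $-\Upsilon'_{b_*}h_e+O(\eta|e|)$ in $C^{s_1}$, and $\Upsilon'_{b_*}h_e=0$. So the correction (13) is $O(\eta|e|)$. Together with (20), this gives
$$u^+=U_b(T)u-e+O(\eta a+\mu^2)\quad\text{in }\mathcal H^{s_1},\tag{27}$$
which proves (22).

Apply $\mathcal P\Pi_{b^+}$ to (27). By Lemma 6(ii),
$$\mathcal P\Pi_{b^+}U_b(T)u=e+O(\mu|e|),\qquad\mathcal P\Pi_{b^+}e=e+O(\eta|e|).$$
Thus $|\mathcal P\Pi_{b^+}u^+|\le C(\eta a+\mu^2)$. Admissibility and (15) give $\|\mathcal C_{b^+}u^+\|_s\le C\mu^2$. Now Lemma 6(iv) proves (23).

For (24), let $|I|\le N-1$. Moser's inequalities bound $g^{\mu\nu}\partial_\mu\partial_\nu\partial^Ih$ in $L^2(\Sigma_3)$ by $C_N\|u(t)\|_N$. Apply the energy inequality to $\partial^Ih^T$ between $\{t=-1\}$ and the uniformly spacelike graph $\varphi_e(\{0\}\times\Sigma_3)$. It bounds the $\mathcal H^N$ norm of the data of $\varphi_e^*h^T$ by
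$$C_N\sup_{|t-T|\le1}\|u(t)\|_N\le C_N'e^{\kappa T}\|u\|_N,$$
where we used Lemma 7. These constants are independent of $T$.

The term (25) contributes $O(|e|)$. Formula (26) contains no derivative of $\tilde g$, so the correction (13) contributes at most $C_N|e|(1+\|\tilde u\|_N)$. Since $|e|\le\min(1,C\|u\|_s)$, estimate (24) follows. ∎

## 7. Proof of Theorem 1

Fix $T\ge2$ with $C_N^*\le e^T$. Choose $\varrho>0$ with $3\varrho\le\eta_0$ and $3C\varrho\le\frac12e^{-\nu T}$, where $C$ is the constant in (23). Let $\mathcal B=\{|b-b_*|<\varrho\}$.

Realize the given data with the lapse and shift of $g_{b_0}$, and apply (13). This gives an admissible pair $(b_0,u_0)$ with $\|u_0\|_N\le C\varepsilon$. Iterate Section 6, setting
$$(b_{k+1},u_{k+1})=(b_k^+,u_k^+),$$
and write $\mu_k,a_k,e_k,g_k$ for the associated objects.

### The bootstrap

Let $B\ge1$ be a constant to be chosen, and assume $B^2\varepsilon\le1$. Suppose the iteration is defined up to index $K$, with
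$$\|u_k\|_s\le B\varepsilon e^{-\nu kT},\qquad|b_k-b_0|\le\varrho\qquad(k\le K).\tag{28}$$
The constants $C$ below are independent of $B$, $K$ and $\varepsilon$.

*High norm.* By (24) and (28), $\|u_k\|_N\le CB\varepsilon e^{(\kappa+1)kT}$ for $k\le K$.

*Interpolation.* By (19),
$$\mu_k\le C\|u_k\|_s^{1-\theta}\|u_k\|_N^\theta\le CB\varepsilon e^{-\nu kT/2},$$
so $\mu_k^2\le C\varepsilon e^{-\nu kT}$. For small $\varepsilon$ we have $\mu_k\le\varrho$, and so $(b_{K+1},u_{K+1})$ is defined.

*Nondecaying part.* By (23), $a_{k+1}\le\frac12e^{-\nu T}a_k+C\varepsilon e^{-\nu kT}$. Put $\hat b=b_{K+1}$. Using (21), we obtain
$$a_k+|b_k-\hat b|\le C\varepsilon e^{-\nu kT}\qquad(k\le K+1).\tag{29}$$

*Low norm.* Linearize about the last parameter $\hat b$, writing
$$u_{k+1}=U_{\hat b}(T)u_k+F_k .$$
The energy estimate gives $\|(U_{b_k}(T)-U_{\hat b}(T))u_k\|_{s_1}\le C|b_k-\hat b|\mu_k$. With (22) and (29), this yields $\|F_k\|_{s_1}\le C\varepsilon e^{-\nu kT}$. Duhamel's formula and Lemma 6(i) now give
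$$\begin{aligned}\|u_{K+1}\|_s&\le a_{K+1}+Ce^{-\alpha(K+1)T}\|u_0\|_{s_1}+C\sum_{k=0}^Ke^{-\alpha(K-k)T}\|F_k\|_{s_1}\\&\le C_0\,\varepsilon\,e^{-\nu(K+1)T},\end{aligned}$$
because $\nu<\alpha$.

Choose $B\ge C_0$ large enough that (28) holds for $K=0$, and then choose $\varepsilon_0$ small. The last estimate and (29) give (28) for $K+1$. By induction, (28) holds for all $k$.

It follows that $b_k$ converges to some $b_\infty$, with $|b_k-b_\infty|\le C\varepsilon e^{-\nu kT}$. By the local energy estimate and Sobolev embedding,
$$|e_k|+\|g_k-g_{b_\infty}\|_{C^{J+4}([0,T+2]\times\Sigma_3)}\le C\varepsilon e^{-\nu kT}.\tag{30}$$

### Global coordinates

For $k\ge1$, the Einstein metrics $g_k$ and $\varphi_{e_{k-1}}^*g_{k-1}^T$ induce the same geometric data on $\{0\}\times\Sigma_2$. By geometric uniqueness [CG], identifying their normal exponential coordinates gives an isometry. It is defined on $[0,t_0]\times\Sigma_1$, for a small $t_0>0$ independent of $k$.

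Composing with $\varphi_{e_{k-1}}$ gives a smooth map $\psi_k$ on this set with
$$\psi_k^*g_{k-1}^T=g_k,\qquad\|\psi_k-\mathrm{id}\|_{C^{J+1}}\le C\varepsilon e^{-\nu kT}.$$
The bound follows from (30) and Gronwall's inequality for the geodesic equation.

Let $\zeta(t)$ be a smooth cutoff, equal to $0$ near $0$ and to $1$ near $t_0$. Put $\Psi_k=\mathrm{id}+\zeta\cdot(\psi_k-\mathrm{id})$. Define $g=g_0$ for $0\le t\le T$. On the slab $kT\le t\le(k+1)T$, using the local time $t-kT$, define
$$g=\Psi_k^*g_{k-1}^T\ \text{ on }[0,t_0]\times\Sigma_1,\qquad g=g_k\ \text{ on }[t_0,T]\times\Sigma_1 .$$

The definitions agree near every junction, and each piece is the pullback of an Einstein metric by a local diffeomorphism. So $g$ is a smooth solution of (1) on $[0,\infty)\times\Sigma_1$ with the required data. The decay estimate follows from (30) and the bound on $\psi_k$. ∎
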